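# Objects, thick subcategories and dimension of the Fukaya category of a closed surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the split-closed derived Fukaya category of a closed surface of genus at least two, over a Novikov field of any characteristic. We give a formula that decomposes every object into closed geodesics with local systems. It yields a complete list of indecomposable objects, and of spherical objects, with no homological hypothesis. We classify all thick subcategories in terms of subsurfaces; in particular, an object is a split-generator if and only if its curves fill the surface. We also prove that the category has Rouquier dimension one.

## 1. Introduction

Let $(\Sigma,\omega)$ be a closed surface of genus $g\ge2$ and area $1$. Let $k$ be any field, and let $\Lambda$ be the Novikov field over $k$, with variable $q$. Let $\mathcal F$ be the $\mathbb Z/2$-graded Fukaya category of [AS, §2]. Its objects are essential unobstructed immersed curves with finite-rank unitary local systems. Put $\mathcal D=D^\pi\mathcal F$.

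### Previous results

Haiden, Katzarkov and Kontsevich [HKK] classified the objects of partially wrapped Fukaya categories of surfaces with boundary. They posed the classification problem for closed surfaces.

For $k=\mathbb C$, Auroux and Smith [AS, Theorem 1.1] proved that a spherical object of $\mathcal D$ with nonzero Chern character is a simple closed curve with a rank-one local system. They showed that this fails without the homological hypothesis. Wu and Zhang [WZ] used their theorem to compute the derived Picard group.

The strongest previous result on general objects is due to Pascaleff and Sibilla [PS, Corollary 6.18]: in characteristic zero, every object is represented by a union of immersed curves with local systems. For the pair of pants, closed geodesics with local systems are matched with indecomposable matrix factorizations in [CJKR, CR].

Special configurations of curves, such as $A_{2g}$-chains, are known to split-generate [Se2, Lemma 6.4], [AS, Proposition 2.15]. Ballard, Favero and Katzarkov [BFK] bounded the generation time of such a generator in terms of $g$. The Rouquier dimension is known to be one for smooth projective curves [Or], and at most one for wrapped categories of punctured surfaces [BC].

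### Results

By Moser's theorem, we may fix a hyperbolic metric whose area form is a multiple of $\omega$. Closed geodesics are always primitive, and we fix one orientation on each. Put $R=\Lambda[z^{\pm1}]$. A local system on a closed geodesic $\gamma$ is an $R$-module $V$, with $z$ acting by the monodromy.

In §2 we define an object $L(\gamma,V)$ of an enlargement of $\mathcal D$ for every finitely generated $V$, unitary or not. Write $P_\gamma=L(\gamma,R)$.

**Theorem A.** *For $X\in\mathcal D$, let $V^i_\gamma$ be the torsion submodule of the $R$-module $\operatorname{Hom}^i(X,P_\gamma)$. These modules are finite-dimensional, all but finitely many vanish, and*
$$X\cong\bigoplus_\gamma\Big(L(\gamma,V^1_\gamma)\oplus L(\gamma,V^0_\gamma)[1]\Big).$$
*The indecomposable objects of $\mathcal D$ are, without repetition,*
$$L(\gamma,R/\mathfrak m^n)[i],\qquad \gamma\text{ a closed geodesic},\quad \mathfrak m\subset R\text{ maximal},\quad n\ge1,\quad i\in\mathbb Z/2.$$
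*Each is isomorphic to a single unobstructed immersed curve with a unitary local system.*

**Corollary 1.1.** *The spherical objects of $\mathcal D$ are exactly the objects $L(\gamma,R/(z-\lambda))[i]$ with $\gamma$ simple and $\lambda\in\Lambda^*$. Such an object is isomorphic to an embedded curve with a unitary local system if and only if one of the following holds:*

- *$\gamma$ is non-separating;*
- *$\gamma$ is separating and $-A_-<\operatorname{val}\lambda<A_+$. Here $A_\pm$ are the areas of the two sides of $\gamma$, and positive flux points into the side of area $A_+$.*

A side of genus $h$ has area $(2h-1)/(2g-2)$. The Auroux–Smith theorem is the non-separating case over $\mathbb C$.

The next theorem extends geometricity from objects to subcategories. A *subsurface* is a union of components of the complement of finitely many disjoint simple closed geodesics. Subsurfaces are open, and we allow $\emptyset$ and $\Sigma$. A *support datum* $(U,Z)$ consists of:

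- a subsurface $U$;
- a set $Z(c)$ of maximal ideals of $R$ for each simple closed geodesic $c$ disjoint from $U$, such that the geodesics with $Z(c)\neq\emptyset$ are pairwise disjoint.

Let $\mathcal D(U,Z)$ consist of the finite direct sums of those $L(\gamma,R/\mathfrak m^n)[i]$ for which $\gamma\subset U$ or $\mathfrak m\in Z(\gamma)$.

**Theorem B.** *The map $(U,Z)\mapsto\mathcal D(U,Z)$ is a bijection from support data to thick subcategories of $\mathcal D$.*

**Corollary 1.2.** *An object split-generates $\mathcal D$ if and only if the geodesics in its decomposition fill $\Sigma$. A symplectomorphism has pseudo-Anosov mapping class if and only if none of its positive powers preserves a thick subcategory other than $0$ and $\mathcal D$.*

**Theorem C.** *The Rouquier dimension of $\mathcal D$ is $1$. More precisely, there is a closed geodesic $\sigma$ such that every object is a summand of the cone of one morphism between finite sums of shifts of $L(\sigma,\Lambda)$.*

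**What is new.** In characteristic zero, the existence of geometric representatives is the theorem of [PS]. Theorem A removes the restriction on the characteristic and gives an explicit complete set of invariants. To our knowledge, Theorems B and C and Corollary 1.2 are new over every field.

**Method.** Two crossing geodesics in the hyperbolic plane determine a morphism, and also a box in the space of geodesics. We use these morphisms to attach a closed set of geodesics to any homological functor. For the functor represented by an object, this set is locally finite, and its points give direct summands.

The construction is inspired by geodesic currents [Bo] and by rectangle measures of persistence modules [CSGO]. The proof of Theorem C is analogous to Orlov's argument for curves [Or], with angles in place of slopes. We use standard Floer theory on surfaces and the background results of [AS, §2]. We do not use the geometricity theorems of [HKK], [AS] or [PS].

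## 2. Floer theory of geodesics

### 2.1. Arbitrary local systems

Write $\Sigma=\mathbb H/\Gamma$. A *curve* is an oriented, essential, unobstructed immersed circle with the bounding spin structure. Its lifts to $\mathbb H$ are properly embedded lines [AS, Lemma 2.2]. Reversing the orientation gives the shift.

Call a curve *balanced* if its total geodesic curvature is zero. This is Seidel's balancing condition [Se2] for the Levi-Civita connection. Closed geodesics and their Hamiltonian push-offs are balanced.

As in [Se2], there are only finitely many rigid Floer discs with given asymptotics and boundary on given balanced curves. Indeed, the integral of the geodesic curvature along a side depends only on its endpoints. By Gauss–Bonnet, the area of a disc is therefore determined by its asymptotics and its index. Gromov compactness gives finiteness. The same argument applies to continuation maps.

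The usual formulas thus define an $A_\infty$-category of balanced curves carrying arbitrary finitely generated $R$-modules. Its Floer complexes are sums of spaces $\operatorname{Hom}_\Lambda$ between fibres. Let $\mathcal D^+$ be its split-closed derived category, and let $L(\gamma,V)\in\mathcal D^+$ be the closed geodesic $\gamma$ with the local system $V$.

Balanced curves with finite-rank unitary local systems form a full subcategory both of this category and of $\mathcal F$. A *chain* is an $A_{2g}$-configuration of simple closed geodesics with trivial rank-one local systems. Every chain split-generates $\mathcal F$ [AS, Proposition 2.15]. We may therefore identify $\mathcal D$ with the thick subcategory of $\mathcal D^+$ generated by any chain.

Let $\mathcal D'\supset\mathcal D$ be the thick subcategory generated by all $L(\gamma,V)$ with $\dim V<\infty$. Both are Hom-finite and idempotent complete, hence Krull–Schmidt. We show in §3 that they coincide.

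We use the following standard facts.

**(S1) Invariance.** A regular homotopy through unobstructed curves that sweeps zero area preserves the isomorphism class [AS, Lemma 2.12]. Likewise, objects of $\mathcal D^+$ may be replaced by small Hamiltonian push-offs.

**(S2) Polygons.** For an ordered list of curves in general position, the operations on increasing sublists can be computed by counting immersed polygons with convex corners. Each polygon is weighted by a sign, by $q^{\mathrm{area}}$, and by parallel transport [Se1, §13b], [Se2, §7], [Ab].

**(S3) Twist triangle.** If simple curves $\zeta,\zeta'$ meet once, then $\zeta$, $\zeta'$ and the Dehn twist $\tau_\zeta\zeta'$ form an exact triangle, up to shifts [Se1], [AS, §2.3].

**(S4) Duality.** Let $Y$ be a shift of $L(\gamma,V)$ with $\dim V<\infty$, and let $X\in\mathcal D'$. Composition, followed by the trace $\operatorname{Hom}^1(Y,Y)\to\Lambda$, is a perfect pairing between $\operatorname{Hom}^1(X,Y)$ and $\operatorname{Hom}^0(Y,X)$. For a curve $X$ this is Poincaré duality. It extends to $\mathcal D'$ by the five lemma.

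**(S5) Exactness.** A short exact sequence of local systems on $\gamma$ gives an exact triangle, because it gives a short exact sequence of Yoneda modules.

### 2.2. Components and angles

We number the sides of polygons counterclockwise, and order $\partial\mathbb H$ clockwise. An *axis* is a lift of a closed geodesic. Distinct axes have no common endpoint.

For crossing geodesics $\ell,\ell'$, let $\theta(\ell,\ell')\in(0,\pi)$ be the clockwise angle from $\ell$ to $\ell'$. It is the interior angle of any polygon with consecutive sides on $\ell$ and $\ell'$.

Call a triple $(\ell_0,\ell_1,\ell_2)$ *positive* if its six endpoints occur in the cyclic order $0,1,2,0,1,2$. For non-concurrent lines, this says that they bound a triangle with sides in counterclockwise order. The angle sum of that triangle is at most $\pi$, so every positive triple satisfies
$$\theta(\ell_0,\ell_2)\ \ge\ \theta(\ell_0,\ell_1)+\theta(\ell_1,\ell_2).\tag{1}$$

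For a lift $\ell$ of $\gamma$, let $V_\ell$ be the space of flat sections of $V$ over $\ell$. Compute Floer groups using push-offs so small that crossing lifts still meet once and disjoint lifts stay disjoint. Every bigon lifts to $\mathbb H$, so the Floer complex splits according to $\Gamma$-orbits of pairs of lifts.

Thus an element $f\in\operatorname{Hom}^*(L(\gamma,V),L(\delta,W))$ is a $\Gamma$-equivariant family of *components* $f_{\ell\ell'}$, indexed by lifts $\ell$ of $\gamma$ and $\ell'$ of $\delta$:

- If $\ell$ and $\ell'$ are disjoint, then $f_{\ell\ell'}=0$.
- If they cross, then $f_{\ell\ell'}\in\operatorname{Hom}_\Lambda(V_\ell,W_{\ell'})$. Its parity is given by the sign of the crossing.
- If $\ell=\ell'$, then $f_{\ell\ell}\in H^*(S^1;\operatorname{Hom}_\Lambda(V,W))=\operatorname{Ext}^0_R(V,W)\oplus\operatorname{Ext}^1_R(V,W)$.

There are finitely many orbits of crossing pairs. Lifting triangles gives the product formula
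$$(f'f)_{\ell_0\ell_2}=\sum_{\ell_1}f'_{\ell_1\ell_2}\cdot f_{\ell_0\ell_1},\tag{2}$$
whose terms are as follows.

- For three distinct lines, the term is $\pm q^{\mathrm{area}}f'_{\ell_1\ell_2}\circ f_{\ell_0\ell_1}$ if the triple is positive, and zero otherwise.
- Components in $\operatorname{Ext}^0$ act by composition.
- A component in $\operatorname{Ext}^1$ annihilates crossing components, by parity. Two components in $\operatorname{Ext}^1$ have zero product, as in the cohomology of a circle.
- Two crossing components with $\ell_2=\ell_0$ have product in $\operatorname{Ext}^1$, by parity.

Give a crossing component the *angle* $\theta(\ell,\ell')$. Give $\operatorname{Ext}^0$ the angle $0$, and $\operatorname{Ext}^1$ the angle $\pi$.

**Lemma 2.1.**

1. *A product of components of angles $\theta$ and $\theta'$ has angle at least $\theta+\theta'$. It vanishes if $\theta+\theta'>\pi$.*
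2. *If $V$ is finite-dimensional and indecomposable, then $\operatorname{End}^0L(\gamma,V)$ is local.*
3. *If $\dim V<\infty$, the torsion of $\operatorname{Hom}^*(L(\delta,V),P_\gamma)$ is zero for $\delta\ne\gamma$. For $\delta=\gamma$ it is isomorphic to $V$, in odd degree.*

*Proof.* Part 1 follows from (1) and the rules above. It shows that the even crossing components form a nilpotent ideal of $\operatorname{End}^0L(\gamma,V)$, with quotient $\operatorname{End}_R(V)$. This proves part 2. For part 3, the crossing components form free $R$-modules, while $\operatorname{Hom}_R(V,R)=0$ and $\operatorname{Ext}^1_R(V,R)\cong V$. ∎

## 3. Flux and monodromy

In this section we identify $L(\gamma,V)$ with an object of $\mathcal F$. Fix $\gamma$ and a lift $\ell$. Use Fermi coordinates $(s,r)$ on $\mathbb H$, where $s$ is nearest-point projection to $\ell\cong\mathbb R$ and $r$ is signed distance from $\ell$.

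Some chain does not contain $\gamma$: apply a high power of a pseudo-Anosov class to any chain. Every object of $\mathcal D$ is then a summand of a twisted complex $T$ with the following properties:

- its entries $b_1,\dots,b_n$ are arbitrarily small push-offs of curves of this chain, with either orientation;
- the curves $b_1,\dots,b_n,\gamma$ are in general position;
- its differential goes from $b_i$ to $b_j$ only for $i<j$.

We call such a $T$ *adapted to $\gamma$*.

**Lemma 3.1.** *For $T$ adapted to $\gamma$, there is $\Delta\geq1$ such that every path made of at most $n$ arcs on lifts of the $b_i$ has $s$-image of diameter less than $\Delta$.*

*Proof.* A geodesic with very long projection to $\ell$ has a tangent line very close to a tangent line of $\ell$. The tangent lines of distinct closed geodesics form disjoint compact subsets of $\mathbb P(T\Sigma)$. So the lifts of the chain have projections of uniformly bounded diameter. The same holds for their push-offs, since $s$ is $1$-Lipschitz. ∎

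A curve $c$ homotopic to $\gamma$ lifts to an embedded circle in the annulus $\mathbb H/\operatorname{Stab}(\ell)$. Its *flux* $t(c)$ is the signed area between this circle and the core. We fix the overall sign in Step 1 below.

Let $V=R/\mathfrak m^n$, and let $t\in\mathbb R$ be the valuation of $z$ in the finite extension $R/\mathfrak m$ of $\Lambda$. All eigenvalues of $q^{-t}z$ on $V$ have valuation zero. Its companion matrix therefore defines a unitary local system $\xi$.

**Proposition 3.2.** *There are curves $c$ homotopic to $\gamma$ with flux $t$, and each satisfies $(c,\xi)\cong L(\gamma,V)$. In particular, $\mathcal D'=\mathcal D$.*

*Proof.* Two essential embedded circles in the annulus with the same flux are isotopic through such circles. By (S1), it suffices to treat one $c$. We may assume $t\ne0$.

*Step 1: interpolation.* Put $c_0=\gamma$. For $1\le j\le N$, let $c_j$ be the curve whose lift $\tilde c_j$ is the graph
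$$r=\varepsilon\big(j+2(-1)^j\sin(2\pi s/\operatorname{length}\gamma)\big).$$
For large $N$, choose $\varepsilon=O(1/N)$ so that $t(c_N)=t$. Consecutive curves meet transversely at two points of the annulus.

Fix a chain not containing $\gamma$. A geodesic crossing $\ell$ meets each line $r=\text{const}$ once, transversely. So, for large $N$, every lift of the chain that crosses $\ell$ meets each $\tilde c_j$ exactly once. These properties persist under small perturbations, so we may assume general position.

Let $Y_j$ be $c_j$ with the local system of monodromy $q^{-t(c_j)}z$ on $V$. Then $Y_0=L(\gamma,V)$ and $Y_N=(c_N,\xi)$.

The two bigons between $c_j$ and $c_{j+1}$ go from the even intersection point to the odd one, with opposite signs. Their areas differ by $\pm(t(c_{j+1})-t(c_j))$, and their boundary paths differ by one full turn. We fix the sign of the flux so that this difference of areas cancels the ratio of monodromies. The identity of $V$, placed at the even point, is then a cocycle $\alpha_j$ from $Y_j$ to $Y_{j+1}$.

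*Step 2: convergence.* Let $T$ be adapted to $\gamma$, using this chain. The differential on $\hom(T,Y_j)$ counts polygons with one side on $\tilde c_j$ and all other sides on lifts of the $b_i$. By Lemma 3.1, the side on $\tilde c_j$ has bounded length.

Composition with $\alpha_j$ counts polygons that instead have two consecutive sides on $\tilde c_j$ and $\tilde c_{j+1}$. The rest of the boundary lies over an interval $J$ of length $\Delta$. Suppose the corner at $\alpha_j$ were more than two periods from $J$. Then two adjacent bigons between $\tilde c_j$ and $\tilde c_{j+1}$ would lie between that corner and $J$. The boundary would wind around them with winding numbers $+1$ and $-1$, as one sees by following a ray $s=\text{const}$ to infinity. An orientation-preserving immersed polygon has no negative winding numbers. So these two sides also have bounded length.

The non-unitary holonomies therefore range over a finite set, and all these counts converge as they do in $\mathcal F$. The $A_\infty$-relations among them hold, because the terms cancel in pairs with the same area and boundary paths.

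*Step 3: composition with $\alpha_j$ is a quasi-isomorphism.* Filtering $T$, it suffices to treat $\hom(b_i,Y_j)\to\hom(b_i,Y_{j+1})$. This map splits over the $\operatorname{Stab}(\ell)$-orbits of lifts $m$ of $b_i$.

If the ends of $m$ do not link those of $\ell$, both summands are acyclic. Indeed, a compactly supported Hamiltonian isotopy of $\mathbb H$ separates $m$ from either line.

Otherwise $m$ meets each line once, and cuts one bigon into two triangles. The triangle containing the even corner gives an isomorphism between the summands. Any other candidate triangle would have a negative winding number.

*Step 4: conclusion.* Put $Y=Y_N\in\mathcal D$ and $L=Y_0$. Choose $T$ having $Y$ and all curves of the chain as summands. Take two copies $T_1,T_2$ of $T$ on distinct push-offs, listing the entries of $T_1$ first. Steps 2 and 3, applied to the combined list, give isomorphisms
$$\Phi_i:\operatorname{Hom}^*(T_i,Y)\to\operatorname{Hom}^*(T_i,L)$$
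that commute with precomposition by morphisms $T_1\to T_2$.

Let $\iota:Y\to T_2$ and $\rho:T_2\to Y$ satisfy $\rho\iota=1$, and put $f=\Phi_2(\rho)\iota:Y\to L$. For $u:T_1\to Y$ we have $\Phi_1(u)=\Phi_1(\rho\iota u)=fu$. Hence $Q=\operatorname{Cone}(f)$ satisfies $\operatorname{Hom}^*(\zeta,Q)=0$ for every curve $\zeta$ of the chain.

By (S4), $\operatorname{Hom}^*(Q,\zeta)=0$ as well, so $\operatorname{Hom}^*(Q,Y)=0$. Thus $L\cong Y\oplus Q$. Since $Y\neq0$ and $L$ is indecomposable, $Y\cong L$. ∎

## 4. The support of a homological functor

Let $\mathcal G$ be the space of unoriented geodesics of $\mathbb H$, viewed as pairs of boundary points. For $a,b,c,d\in\partial\mathbb H$ in cyclic order, the *box* $(a,b)\times(c,d)\subset\mathcal G$ consists of the geodesics with one end in each of these open arcs.

We denote this box by $B(m,m')$, where $m=\{b,d\}$ and $m'=\{a,c\}$. Thus
$$\ell\in B(m,m')\iff(\ell,m,m')\text{ is positive}.$$
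The box is *periodic* if $m$ and $m'$ are axes. Axes are dense in $\mathcal G$, and $m,m'$ can be perturbed independently. So every box can be approximated by periodic ones.

For crossing axes $\ell,\ell'$, a functional $\varphi$ on $V_\ell$, and $w\in W_{\ell'}$, let $[w\otimes\varphi]_{\ell\ell'}$ be the morphism with component $w\otimes\varphi$ at $(\ell,\ell')$ and no components outside the orbit of this pair. We call it *elementary*.

If $m$ is a lift of $\gamma$, write $P_m$ for $P_\gamma$ together with a generator $e_m$ of its $R$-module of flat sections over $m$. Let $e_m^*$ be the functional with $e_m^*(z^je_m)=\delta_{j0}$. For a periodic box $B=B(m,m')$, define
$$x_B=x_{mm'}=[e_{m'}\otimes e_m^*]_{mm'}:P_m\to P_{m'}.$$
Different choices of generators change $x_B$ by automorphisms of its source and target. We suppress degree shifts, and write $\doteq$ for equality up to a nonzero scalar.

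Since $e_m^*(z^je_m)=\delta_{j0}$, only one orbit of triples contributes to the following product. For $\ell\ne\ell'$ both crossing $m$, formula (2) gives
$$[w\otimes e_m^*]_{m\ell'}\circ[e_m\otimes\varphi]_{\ell m}\doteq
\begin{cases}[w\otimes\varphi]_{\ell\ell'}&\text{if }(\ell,m,\ell')\text{ is positive},\\0&\text{otherwise.}\end{cases}\tag{3}$$

**Lemma 4.1.** *If a periodic box $B$ contains $\overline{B(\ell,\ell')}$, then every elementary morphism at $(\ell,\ell')$ factors through $x_B$.*

*Proof.* Write $B=B(m,m')$. The eight endpoints occur in the order $\ell,m,m',\ell'$, repeated twice. Applying (3) twice gives
$$[w\otimes\varphi]_{\ell\ell'}\doteq[w\otimes e_{m'}^*]_{m'\ell'}\circ x_B\circ[e_m\otimes\varphi]_{\ell m}.\qquad∎$$

Let $H$ be a covariant homological functor from $\mathcal D^+$ to $\mathbb Z/2$-graded vector spaces, commuting with the shift. Define
$$\operatorname{supp}H=\{\eta\in\mathcal G:\ H(x_B)\ne0\text{ for every periodic box }B\ni\eta\}.$$
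This set is closed and $\Gamma$-invariant. The next lemma allows us to glue vanishing statements from adjacent boxes.

**Lemma 4.2.** *Let $a',a,b,b',c,y',y,d$ be in cyclic order. Suppose that*
$$\ell_0=\{b,d\},\quad\ell_1=\{a',y'\},\quad\ell_2=\{b',y\},\quad\ell_3=\{a,c\}$$
*are axes. Write $x_{ij}=x_{\ell_i\ell_j}$. If $H(x_{01})=0$ and $H(x_{23})=0$, then $H(x_{03})=0$.*

*Proof.* The lines $\ell_0,\ell_2$ are disjoint, as are $\ell_1,\ell_3$. The other pairs cross. The four lines form a figure $\#$, with $\ell_0,\ell_1,\ell_2,\ell_3$ as its left, bottom, right and top lines. They bound no triangle and exactly one quadrilateral, whose sides are in counterclockwise order. After small push-offs, (S2) gives the chain-level identities
$$\mu^2(x_{12},x_{01})=0,\qquad\mu^2(x_{23},x_{12})=0,\qquad\mu^3(x_{23},x_{12},x_{01})\doteq x_{03}.$$

Let $C=\operatorname{Cone}(x_{01})[-1]$, with its canonical map $\alpha:C\to P_{\ell_0}$. By the first identity, $x_{12}$ defines a closed morphism $\beta:C\to P_{\ell_2}$. By the other two, $x_{23}\beta\doteq x_{03}\alpha$. Since $H(x_{01})=0$, the map $H(\alpha)$ is onto. Since $H(x_{23})=0$, it follows that $H(x_{03})=0$. ∎

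**Lemma 4.3.** *If $\overline{B(\ell,\ell')}$ misses $\operatorname{supp}H$, then $H$ kills every elementary morphism at $(\ell,\ell')$.*

*Proof.* Call a closed box *null* if it lies in a periodic box $B$ with $H(x_B)=0$. Cut a closed box $Q=[a_0,b_0]\times[c_0,d_0]$ at a point $y_0\in(c_0,d_0)$, and suppose that both halves are null. We claim that $Q$ is null.

Choose four axes as in Lemma 4.2, with:

- $a',a$ just before $a_0$, and $b,b'$ just after $b_0$;
- $c$ just before $c_0$, and $d$ just after $d_0$;
- $y'$ just before $y_0$, and $y$ just after $y_0$.

Then $B(\ell_0,\ell_1)=(a',b)\times(y',d)$ and $B(\ell_2,\ell_3)=(a,b')\times(c,y)$ are arbitrarily small enlargements of the two halves. By Lemma 4.1, $H$ kills $x_{01}$ and $x_{23}$. So it kills $x_{03}$, whose box $(a,b)\times(c,d)$ contains $Q$. This proves the claim. By symmetry, it also holds for cuts of the first arc.

By compactness, all cells of a sufficiently fine grid on $\overline{B(\ell,\ell')}$ are null. By the claim, $\overline{B(\ell,\ell')}$ is null. Now apply Lemma 4.1. ∎

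**Lemma 4.4.** *A periodic box $B$ contains at most $\operatorname{rank}H(x_B)$ points of $\operatorname{supp}H$, whenever this rank is finite.*

*Proof.* Write $B=B(m,m')=(a,b)\times(c,d)$. Take distinct points $\eta_i=(u_i,v_i)$ of $B\cap\operatorname{supp}H$, for $1\le i\le n$. Choose very small periodic boxes
$$B_i=B(\ell_i,\ell_i')=(a_i,b_i)\times(c_i,d_i)\ni\eta_i.$$
Consider the block matrix with entries
$$M_{ji}=H(x_{m'\ell_j'}\circ x_B\circ x_{\ell_im}).$$
It factors through $H(x_B)$. By (3), $M_{ii}\doteq H(x_{B_i})\neq0$.

Also by (3), $M_{ji}\ne0$ requires $(\ell_i,m',\ell_j')$ to be positive. This means $a_j<b_i$ and $c_j<d_i$. For small enough boxes, it forces $u_j\le u_i$ and $v_j\le v_i$. So $M$ is block triangular when the $\eta_i$ are ordered lexicographically. Its rank is therefore at least $n$. ∎

For $X\in\mathcal D$, put $H_X=\operatorname{Hom}^*(X,-)$.

**Proposition 4.5.** *Every geodesic in $\operatorname{supp}H_X$ is an axis. If $X\ne0$, then $\operatorname{supp}H_X\ne\emptyset$.*

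*Proof.* Write $X$ as a summand of a twisted complex of rank-one balanced curves. Composition with $x_B$ is computed by finitely many polygons in $\Sigma$. Each contributes a map of finite rank, since the coefficient of $x_B$ has rank one. Hence $H_X(x_B)$ has finite rank. By Lemma 4.4, $\operatorname{supp}H_X$ is locally finite.

Let $K\subset\mathbb H$ be a compact fundamental domain. The geodesics meeting $K$ form a compact set, so only finitely many of them lie in the support. A geodesic $\eta$ in the support meets $hK$ for infinitely many $h\in\Gamma$. Two of the corresponding geodesics $h^{-1}\eta$ must coincide. So $\eta$ has nontrivial stabilizer and is an axis.

Now suppose the support is empty. By Lemma 4.3, $H_X$ kills all morphisms between finite-rank objects on distinct closed geodesics. Let $\zeta,\zeta'$ be adjacent curves of a chain. By Proposition 3.2, the three objects of the triangle (S3) lie on three distinct closed geodesics. So $H_X$ kills all three maps, and exactness gives $H_X(\zeta)=0$. This holds for every curve of the chain, so $X=0$. ∎

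## 5. From the support to direct summands

Fix a closed geodesic $\gamma$ and a lift $\ell$. For $X\in\mathcal D$, the $R$-module $\operatorname{Hom}^*(X,P_\gamma)$ is finitely generated. Define
$$\tau(X)=\dim_\Lambda\operatorname{tors}\operatorname{Hom}^*(X,P_\gamma),\qquad\nu(X)=\min_{B\ni\ell}\operatorname{rank}H_X(x_B),$$
where $B$ ranges over periodic boxes. By Lemma 4.1, every sufficiently small $B$ attains the minimum. So $\nu$, like $\tau$, is additive on direct sums. Moreover, $\nu(X)>0$ exactly when $\ell\in\operatorname{supp}H_X$. We will show that $\nu=\tau$.

**Lemma 5.1.** *If $\tau(X)>0$, then $X$ has a summand of the form $L(\gamma,R/\mathfrak m^n)[i]$.*

*Proof.* Put $P=P_\gamma$. After shifting $X$, the module $M=\operatorname{Hom}^0(X,P)$ has a direct summand $Ry\cong R/p^n$, with $p$ irreducible. Put $L=L(\gamma,R/p^n)$. By (S5), there is an exact triangle
$$L[-1]\xrightarrow{\ \partial\ }P\xrightarrow{\ p^n\ }P\xrightarrow{\ \rho\ }L.$$
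Since $p^ny=0$, we have $y=\partial u$ for some $u:X\to L[-1]$. Since $p^{n-1}y\notin p^nM$, we have $\rho p^{n-1}\partial u\ne0$. By (S4), there is $v:L[-1]\to X$ with
$$\rho\,p^{n-1}\partial\,uv\ne0.$$

The element $\partial$ lies in $N=\operatorname{tors}\operatorname{Hom}^0(L[-1],P)\cong R/p^n$. If $uv$ were nilpotent, precomposition with it would be a nilpotent $R$-linear endomorphism of $N$. Then $\partial uv\in pN$, so $p^{n-1}\partial uv=0$, a contradiction. By Lemma 2.1(2), $uv$ is invertible. Hence $L[-1]$ is a summand of $X$. ∎

**Lemma 5.2.** *For every $X\in\mathcal D$, we have $\nu(X)\ge\tau(X)$.*

*Proof.* By additivity and Lemma 5.1, it suffices to treat $X=L(\gamma,V)$, for which $\tau(X)=\dim V$. Let $B(m,m')$ be a periodic box containing $\ell$. By (3),
$$x_{mm'}\circ[e_m\otimes\varphi]_{\ell m}\doteq[e_{m'}\otimes\varphi]_{\ell m'}$$
for every $\varphi\in V_\ell^*$. So the rank is at least $\dim V$. ∎

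**Lemma 5.3.** *If $T$ is adapted to $\gamma$, then $\nu(T)\le\tau(T)$.*

*Proof.* Use $s$ and $\Delta$ from §3.

*Step 1: cutting cocycles.* The complex $C=\hom(T,P_\ell)$ is free of finite rank over $R$. As a $\Lambda$-vector space, it has a basis given by the intersections of $\ell$ with lifts of the $b_i$. Its differential $d$ counts polygons with one side on $\ell$. By Lemma 3.1, it changes $s$ by less than $\Delta$. So $d$ extends to the space $\widehat C$ of arbitrary infinite sums of basis points.

Choose the origin $o\in\ell$ away from the basis points. Let $\chi$ be truncation to $s>0$, and put
$$\kappa=d\chi-\chi d:\widehat C\to C.$$
This map counts the polygons whose side on $\ell$ passes through $o$, with an extra sign recording the direction of passage. Thus $\kappa y$ is supported in $I=[-\Delta,\Delta]$ and depends only on $y|_I$.

If $y\in\widehat C$ is a cocycle, then $\kappa y=d(\chi y)$ is a cocycle in $C$. It becomes exact in the complex of sums whose support is bounded below. That complex is $C\otimes_RF$, where $F$ is the field $\Lambda((z))$ or $\Lambda((z^{-1}))$. So the class of $\kappa y$ is $R$-torsion.

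Let $K$ be the image under $\kappa$ of the cocycles of $\widehat C$. Let $K_0\subset K$ be the subspace of elements that are exact in $C$. Then $K$ is finite-dimensional, and
$$\dim K/K_0\le\tau(T).$$

For all sufficiently large $N$, the following hold.

**(a)** Every element of $K_0$ equals $dw$ for some $w$ supported in $|s|\le N-2\Delta$.

**(b)** If $y\in\widehat C$ and $dy$ vanishes on $|s|\le N-2\Delta$, then $\kappa y\in K$.

Statement (a) holds because $K_0$ is finite-dimensional. For (b), the restrictions $y|_I$ of such elements form a finite-dimensional space that decreases with $N$. It therefore stabilizes. Each element of the stable space extends to a cocycle of $\widehat C$. Indeed, a system of linear equations, each involving finitely many unknowns, is solvable if all its finite subsystems are.

Fix such an $N$, with no basis point at $s=\pm N$.

*Step 2: a small box morphism equals $\kappa$.* Take two geodesics through $o$ making very small angles with $\ell$, one in each direction. Approximate them by axes $m,m'$, labelled so that $\ell\in B=B(m,m')$. Then $\theta(m,m')$ is close to $\pi$. Pass to small push-offs to achieve general position.

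Inside the slab $|s|\le N$, each of $m,m'$ is a single arc, as $C^1$-close to $\ell$ as we wish. Orient both parallel to $\ell$. Then $x_B$ is odd.

Within the slab, the basis points of $\hom(T,P_m)$ and $\hom(T,P_{m'})$ correspond to those of $C$. So do the polygons between them, since moving $\ell$ to $m$ or $m'$ in the slab passes no crossing of the $b_i$. Rescale each basis point by $q^a$, where $a$ is the appropriately signed area of the thin region between its line and $\ell$, measured from $o$. The three differentials then have the same matrix entries within the slab. By Lemma 3.1, each changes $s$ by less than $\Delta$ everywhere.

Composition with $x_B$ counts polygons with consecutive sides on $m$ and $m'$. Their corner at $m\cap m'$ has angle close to $\pi$, so these two sides leave it in opposite $s$-directions. By Lemma 3.1, both end within $s$-distance $\Delta$ of the corner. Straightening the corner is therefore a bijection onto the polygons counted by $d$ whose side on $\ell$ passes through $o$.

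After the rescaling, the area weights agree up to one overall scalar. In the sign rule for polygons [Se2, §7], subdividing a side at an odd corner changes the sign exactly when the side runs against the orientation of its curve. This is the sign that occurs in $\kappa$. Hence
$$x_B\circ y\doteq\kappa(y_N)\qquad\text{for all }y\in\hom(T,P_m),$$
where $y_N\in C$ is the part of $y$ in the slab.

*Step 3: the rank bound.* If $y$ is a cocycle, then $dy_N$ vanishes on $|s|\le N-2\Delta$. By (b), $x_B\circ y\in K$. By (a), every element of $K_0$ is exact in $\hom(T,P_{m'})$. Therefore
$$\operatorname{rank}H_T(x_B)\le\dim K/K_0\le\tau(T).\qquad∎$$

**Proof of Theorem A.** Given $X$ and $\gamma$, choose $X'$ such that $X\oplus X'$ is isomorphic to a twisted complex adapted to $\gamma$. The additive function $\nu-\tau$ is nonnegative by Lemma 5.2. It vanishes on $X\oplus X'$ by Lemma 5.3. Hence $\nu(X)=\tau(X)$.

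Let $X$ be indecomposable. By Proposition 4.5, its support contains a lift of some closed geodesic $\gamma$. For this $\gamma$ we have $\tau(X)=\nu(X)>0$. Lemma 5.1 gives $X\cong L(\gamma,R/\mathfrak m^n)[i]$.

Conversely, these objects are indecomposable by Lemma 2.1(2). By Proposition 3.2, they lie in $\mathcal D$ and are represented by curves with unitary local systems. Lemma 2.1(3) shows that they are pairwise non-isomorphic. Together with the Krull–Schmidt property, it also gives the decomposition formula. ∎

**Proof of Corollary 1.1.** A spherical object is indecomposable, so it is a shift of $L(\gamma,V)$ with $V$ cyclic. Let $j$ be the self-intersection number of $\gamma$. By §2.2,
$$\dim\operatorname{End}^*L(\gamma,V)=2\dim V+2j(\dim V)^2.$$
This equals $2$ exactly when $j=0$ and $\dim V=1$. In that case the object is spherical.

By Proposition 3.2 and uniqueness in Theorem A, $L(\gamma,R/(z-\lambda))$ is represented by an embedded curve exactly when some embedded curve isotopic to $\gamma$ has flux $\operatorname{val}\lambda$. If $\gamma$ is non-separating, every real flux occurs [AS, Lemma 2.10]. If $\gamma$ is separating, an embedded curve of flux $t$ has sides of areas $A_-+t$ and $A_+-t$. These can be any two positive numbers with sum $1$. ∎

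## 6. Thick subcategories

**Lemma 6.1.** *Let $H$ be a homological functor as in §4, and let $\ell$ be a lift of $\gamma$.*

1. *If $H(L(\gamma,V))=0$ for some finite-dimensional $V\neq0$, then no geodesic of $\operatorname{supp}H$ crosses $\ell$.*
2. *If no geodesic of $\operatorname{supp}H$ crosses or equals $\ell$, then $H(L(\gamma,V))=0$ for every finite-dimensional $V$.*

*Proof.* (1) Let $\eta$ cross $\ell$, and let $h$ generate $\operatorname{Stab}(\ell)$. Choose a small periodic box $B=B(m,m')$ containing $\eta$. Then $(m,\ell,m')$ is positive. If $B$ is small enough, $m$ is disjoint from $h^jm'$ for all $j\neq0$, because $h^j$ moves both ends of $\eta$ towards the same end of $\ell$.

Choose $v\in V_\ell$ and $\varphi\in V_\ell^*$ with $\varphi(v)=1$. In the product
$$[e_{m'}\otimes\varphi]_{\ell m'}\circ[v\otimes e_m^*]_{m\ell},$$
only the orbit of the triple $(m,\ell,m')$ contributes. So this product is a nonzero multiple of $x_B$. It factors through $L(\gamma,V)$, so $H(x_B)=0$ and $\eta\notin\operatorname{supp}H$.

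(2) No geodesic of the support shares an endpoint with $\ell$. Otherwise its translates under $\operatorname{Stab}(\ell)$ would accumulate on $\ell$, which would then lie in the support. Every geodesic in $\overline{B(\ell,m)}$ or $\overline{B(m,\ell)}$ crosses $\ell$ or shares an endpoint with it. By Lemma 4.3, $H$ kills all elementary morphisms into or out of objects on $\gamma$.

Choose an axis $m$ crossing $\ell$, lifting a closed geodesic $\delta$. Choose $W$ with $\dim W=\dim V$. Let $f:L(\gamma,V)\to L(\delta,W)[i]$ have an invertible component at $(\ell,m)$, and no components outside that orbit. Complete it to a triangle
$$E\xrightarrow{\ u\ }L(\gamma,V)\xrightarrow{\ f\ }L(\delta,W)[i].$$
Since $H(f)=0$, the map $H(u)$ is onto. By Theorem A,
$$E\cong L(\gamma,V_0)\oplus L(\gamma,V_1)[1]\oplus E',$$
where $E'$ is a sum of objects on other geodesics. Apart from crossing components, $u$ has only the components $u_0\in\operatorname{Hom}_R(V_0,V)$ and $u_1\in\operatorname{Ext}^1_R(V_1,V)$.

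Restrict the equation $fu=0$ to $L(\gamma,V_0)$, and take its component at $(\ell,m)$. All nonzero components of $f$ have angle $\theta(\ell,m)$. By Lemma 2.1(1), crossing components of $u$ contribute only to strictly larger angles. So $f_{\ell m}u_0=0$, and $u_0=0$. It follows that $H(u_1)$ is onto $H(L(\gamma,V))$.

Apply the same argument to $V_1$. It gives a class $u_2\in\operatorname{Ext}^1_R(V_2,V_1)$ with $H(u_2)$ onto. Then $H(u_1u_2)$ is onto. But $u_1u_2=0$, so $H(L(\gamma,V))=0$. ∎

We recall the subsurface filled by a family of geodesics. Let $\mathcal C$ be a set of closed geodesics, each of which crosses a member of $\mathcal C$, possibly itself. There is a unique subsurface $U(\mathcal C)$ with the following property:

$(*)$ *It contains every member of $\mathcal C$, and every complete geodesic meeting it crosses a member of $\mathcal C$.*

For finite $\mathcal C$, take a regular neighbourhood of the union, add the complementary discs, and straighten the boundary. Inside this subsurface, the complementary regions of $\mathcal C$ are discs and boundary collars. Their lifts are bounded, or lie within bounded distance of a boundary geodesic. This gives $(*)$.

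If $\mathcal C\subset\mathcal C'$, then $(*)$ shows that the boundary of $U(\mathcal C')$ misses $U(\mathcal C)$. Hence $U(\mathcal C)\subset U(\mathcal C')$, which also proves uniqueness. Increasing sequences of subsurfaces stabilize: their Euler characteristics are bounded, and at constant Euler characteristic a strict inclusion removes boundary curves. This extends the construction to infinite $\mathcal C$. Finally, every subsurface is filled by the closed geodesics it contains.

**Proof of Theorem B.** *Each $\mathcal D(U,Z)$ is thick.* Let $c_1,\dots,c_n$ be the boundary geodesics of $U$ together with the geodesics for which $Z(c)\neq\emptyset$. They are pairwise disjoint. Consider the following conditions on $X\in\mathcal D$:

1. $\operatorname{Hom}^*(X,P_{c_j})$ is $R$-torsion for all $j$.
2. $\operatorname{Hom}^*(X,L(c_j,R/\mathfrak m))=0$ whenever $\mathfrak m\notin Z(c_j)$.
3. $\operatorname{Hom}^*(X,P_\delta)=0$ for every closed geodesic $\delta$ disjoint from $U$ and from all the $c_j$.

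Each defines a thick subcategory. Take $X=L(\gamma,V)$ and apply §2.2. The first condition says that $\gamma$ crosses no $c_j$. Given this, the third says that $\gamma\subset U$ or $\gamma$ is some $c_j$. In the latter case, the second says that $V$ is supported in $Z(c_j)$. By Theorem A, the three conditions define exactly $\mathcal D(U,Z)$.

*Injectivity.* Among the geodesics occurring in $\mathcal D(U,Z)$, those crossing another such geodesic are exactly the ones in $U$. They determine $U$. The sets $Z(c)$ are then read off from the remaining indecomposable objects.

*Surjectivity.* Let $\mathcal T\subset\mathcal D$ be thick. Let $\mathcal C_0$ be the set of geodesics of its indecomposable objects. Let $\mathcal C\subset\mathcal C_0$ consist of those that cross a member of $\mathcal C_0$, and put $U=U(\mathcal C)$.

Let $Y=L(\gamma,V)$ with $\gamma\subset U$ and $\dim V<\infty$. Consider the homological functor
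$$H=\operatorname{Hom}^*_{\mathcal D^+/\mathcal T}(Y,-)$$
defined by the Verdier quotient. It vanishes on $\mathcal T$. By Lemma 6.1(1) and $(*)$, no geodesic of its support meets the preimage of $U$. By Lemma 6.1(2), $H(Y)=0$. So $Y$ is zero in the quotient, and $Y\in\mathcal T$.

The members $c$ of $\mathcal C_0\setminus\mathcal C$ are simple, pairwise disjoint, and disjoint from $U$. For each $\mathfrak m$ and $n\ge1$ there is an exact sequence
$$0\to R/\mathfrak m^n\to R/\mathfrak m^{n+1}\oplus R/\mathfrak m^{n-1}\to R/\mathfrak m^n\to0.$$
By (S5), $\mathcal T$ contains $L(c,R/\mathfrak m^n)$ either for all $n\geq1$ or for none. Let $Z(c)$ be the set of $\mathfrak m$ for which the first case holds, and let $Z$ be empty on all other geodesics. Then $\mathcal T=\mathcal D(U,Z)$. ∎

**Proof of Corollary 1.2.** A finite set of closed geodesics fills exactly when every simple closed geodesic crosses one of them. The first statement therefore follows from Theorem B.

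A symplectomorphism acts on the geodesics of objects through its mapping class. A nonzero proper thick subcategory determines the nonempty multicurve $c_1\cup\dots\cup c_n$ above. No positive power of a pseudo-Anosov class preserves such a multicurve.

For any other mapping class, some positive power fixes the isotopy class of a simple closed geodesic $c$, by the Nielsen–Thurston classification. That power preserves the thick subcategory of all objects on $c$. ∎

## 7. Rouquier dimension

Consider geodesics $\eta_0,\ell,\ell'$ through a point $o\in\mathbb H$, with $\theta(\eta_0,\ell)=\pi/4$. Assume that $\ell'=\ell$ or $\theta(\ell,\ell')\le\pi/2$. Then $\theta(\eta_0,\ell')\in[\pi/4,3\pi/4]$.

These configurations form a compact family up to isometry. So there are constants $\varepsilon,A>0$ with the following property. If a geodesic $\eta$ has a tangent line within $\varepsilon$ of $T_o\eta_0$, then:

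- $\eta$ crosses $\ell$ and $\ell'$, and $(\eta,\ell,\ell')$ is positive when $\ell\neq\ell'$;
- the projection of $\ell\cup\ell'$ to $\eta$ has diameter less than $A$.

By transitivity of the geodesic flow and the closing lemma, there is a closed geodesic $\sigma$ of length greater than $A$ whose tangent lines are $\varepsilon$-dense in $\mathbb P(T\Sigma)$. Put $G=L(\sigma,\Lambda)$, with trivial monodromy. Call a morphism $f$ a *ghost* if $\operatorname{Hom}^*(G,f)=0$.

**Lemma 7.1.** *The composite of any two ghosts in $\mathcal D$ is zero.*

*Proof.* The matrix entries of a ghost between direct sums are ghosts. By Theorem A and Lemma 2.1(1), it suffices to show that a ghost $f\in\operatorname{Hom}^i(L(\gamma,V),L(\delta,W))$ has no nonzero component of angle at most $\pi/2$.

Suppose $f_{\ell\ell'}$ is such a component. It is a linear map $V_\ell\to W_{\ell'}$, so we may choose $v$ with $f_{\ell\ell'}(v)\ne0$. Choose $o\in\ell\cap\ell'$ and a lift $\eta$ of $\sigma$ as above. Put $u=[v\otimes1]_{\eta\ell}\in\operatorname{Hom}^*(G,L(\gamma,V))$.

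Let $h$ generate $\operatorname{Stab}(\eta)$. By (2),
$$(fu)_{\eta\ell'}=\sum_{j\in\mathbb Z}f_{h^j\ell,\,\ell'}\cdot u_{\eta,\,h^j\ell}.$$
For $j\ne0$, the lines $h^j\ell$ and $\ell'$ have disjoint projections to $\eta$. They are therefore disjoint, and the term vanishes. The term $j=0$ is a nonzero multiple of $f_{\ell\ell'}(v)$. So $fu\neq0$, and $f$ is not a ghost. ∎

**Proof of Theorem C.** Given $X_0\in\mathcal D$, form the evaluation triangles
$$\operatorname{Hom}^*(G,X_j)\otimes G\longrightarrow X_j\longrightarrow X_{j+1},\qquad j=0,1.$$
Both maps $X_j\to X_{j+1}$ are ghosts. By Lemma 7.1, the composite $X_0\to X_2$ is zero, so $X_0$ is a summand of its fibre. By the octahedral axiom, that fibre is the cone of a morphism between finite sums of shifts of $G$. Hence the dimension, in the sense of [Ro], is at most $1$.

A $2$-periodic Krull–Schmidt triangulated category of dimension $0$ has finitely many indecomposable objects. By Theorem A, $\mathcal D$ has infinitely many. ∎
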